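\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorol}[introtheorem]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\V}{\mathbb V}\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}
\newcommand{\p}{\mathfrak p}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ch}{\mathrm{Ch}}\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\dv}{\operatorname{div}}

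\title[Supersingular cycles and Shafarevich-Tate groups]{Supersingular cycles and finiteness of Shafarevich-Tate groups for $\mathrm U(1,2r)$ Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the weight zero Galois representations attached to a conjugate self-dual cusp form of minimal regular weight on $\GL_{2r+1}$ over a CM field. Under a large image hypothesis, we prove that their Bloch-Kato Shafarevich-Tate group, taken over all primes at once, is finite. The integer $r$, the CM field and the ramification of the form are arbitrary. The proof rests on a property of the maximal Bruhat-Tits strata of unitary Shimura varieties: after inverting one integer, their generic combinations at all inert primes become rationally trivial on the integral model.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

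The supersingular locus of a unitary Shimura variety of signature $(1,n-1)$ at an inert prime is among the best understood basic loci. Vollaard and Wedhorn \cite{Vo,VW} decomposed it into Deligne-Lusztig varieties, the Bruhat-Tits (BT) strata, and Muller \cite{Mu} matched these with the EKOR strata at every parahoric level. Such descriptions matter in arithmetic because the strata are algebraic cycles with no counterpart in characteristic zero. When $n=2r+1$, the maximal strata at hyperspecial level have middle dimension, and Xiao and Zhu \cite{XZ} showed that they give non-zero Tate classes under a genericity condition.

Beilinson's conjectures predict that such a cycle is the boundary of a motivic class on the generic fiber. Equivalently, it should be torsion in the Chow group of the integral model. Mildenhall \cite{Mi} and Flach \cite{Fl} proved statements of this kind for the square of a modular curve, and Flach deduced a finiteness theorem for the symmetric square of an elliptic curve. Their classes come from modular units. So does the Euler system of Loeffler, Skinner and Zerbes for $\mathrm{GU}(2,1)$ over an imaginary quadratic field \cite{LSZ}, which bounds Selmer groups when it is non-zero \cite{Man}. Compact Shimura varieties have no modular units. In this paper we construct the classes for every $r$, with denominators supported on a set of primes independent of the characteristic. This uniformity is what gives the finiteness of the whole Shafarevich-Tate group.

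\subsection*{The supersingular cycles}

Let $E/F$ be a CM extension with $F\neq\Q$. Let $r\geq1$, $n=2r+1$ and $m=r+1$. Let $\V$ be an $E/F$-hermitian space of signature $(n-1,1)$ at one real place and $(n,0)$ at the others, and put $G=\mathrm U(\V)$. We call a rational prime \emph{split} if every place of $F$ above it splits in $E$. We fix:
\begin{itemize}
\item a finite set $S$ of rational primes, containing $2$ and those ramified in $E$, such that $\cO_{F,S}=\cO_F[1/S]$ and $\cO_{E,S}=\cO_E[1/S]$ are principal;
\item an $\cO_{E,S}$-lattice $\Lambda\subset\V$ with $\Lambda=a\Lambda^\vee$ for a squarefree $a\in\cO_{F,S}$;
\item a neat level $K=\prod K_v$ which is the stabilizer of $\Lambda$ outside $S$, and a principal congruence subgroup of $\GL_n(\cO_v)$ above the split primes of $S$;
\item a place $w$ of $F$ above a split prime of $S$, with $K_w=\GL_n(\cO_w)$.
\end{itemize}
The Shimura variety $X$ of level $K$ is projective of dimension $2r$ over $E$. Let $\cX$ be its smooth canonical model over $\cO_{E,S}$. By an \emph{inert prime} we mean a prime $\p\nmid a$ of $\cO_{F,S}$ which is inert in $E$. Let $\cY_\p$ be the set of irreducible components of the supersingular locus at $\p$. It is a Shimura set for a totally definite unitary group $G^\p$, so $\CC[\cY_\p]$ decomposes according to automorphic representations $\pi$ of $G^\p$. We say that $\pi$ is \emph{generic} if
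\begin{enumerate}
\item[(i)] its partial standard $L$-function is finite and non-zero at $s=1$;
\item[(ii)] above $S$, each $\pi_v$ is tempered and has a non-zero theta lift to $\mathrm U(m,m)$;
\item[(iii)] $1$ is not a Satake parameter of $\pi_w$.
\end{enumerate}
Condition (i) holds if $\pi$ has cuspidal base change, and the lift in (ii) is always non-zero at a split place. A cycle in $\Z[\cY_\p]$ is \emph{generic} if it involves only generic representations.

\begin{introtheorem}[Theorem \ref{uniform} and Proposition \ref{generic}]\label{A}
There is an integer $N\geq1$ such that, for every inert prime $\p$, every generic cycle in $\Z[\cY_\p]$ vanishes in $\mathrm{CH}^{r+1}(\cX)\otimes\Z[1/N]$.
\end{introtheorem}

\subsection*{Selmer and Shafarevich-Tate groups}

Now let $E/F$ be any CM extension, with $F=\Q$ allowed. Let $\Pi$ be a conjugate self-dual cuspidal automorphic representation of $\GL_n(\A_E)$ whose archimedean component has the infinitesimal character of the trivial representation. Let $(V_\lambda)$ be the associated compatible system, normalized to have weight $0$. We write $\ell$ for the residue characteristic of $\lambda$. Choose stable lattices $V_\lambda^\circ$, with reductions $\overline V_\lambda$. Following Bloch and Kato \cite{BK}, put
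\[
\Sha(\Pi)=\bigoplus_\lambda \operatorname{coker}\big(H^1_f(E,V_\lambda)\to H^1_f(E,V_\lambda/V^\circ_\lambda)\big).
\]
Each summand is finite. Their conjectures predict that $\Sha(\Pi)$ is finite and, as $L(1,\Pi^\vee)\neq0$, that $H^1_f(E,V_\lambda)=0$. For $n=1$ this is the finiteness of class groups.

We say that $V_\lambda$, or $\overline V_\lambda$, is \emph{large} if
\begin{enumerate}
\item[(a)] it is absolutely irreducible and not self-dual;
\item[(b)] its first cohomology for the image of $\mathrm{Gal}_E$ vanishes;
\item[(c)] some element of $\mathrm{Gal}_E$ does not have the eigenvalue $1$;
\item[(d)] $1$ is a simple eigenvalue of $\gamma^2$ for some $\gamma\in\mathrm{Gal}_F\setminus\mathrm{Gal}_E$.
\end{enumerate}

\begin{introtheorem}[Section \ref{secSelmer}]\label{B}
Let $\Pi$ be as above.
\begin{enumerate}
\item There is an integer $N\geq 1$ such that $H^1_f(E,V_\lambda/V_\lambda^\circ)=0$ whenever $\lambda\nmid N$ and $\overline V_\lambda$ is large. In particular, if $\overline V_\lambda$ is large for almost all $\lambda$, then $\Sha(\Pi)$ is finite.
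\item If $V_\lambda$ is large and $\Pi$ is unramified above $\ell$, then $H^1_f(E,V_\lambda)=0$.
\end{enumerate}
\end{introtheorem}

We assume neither ordinarity nor the non-vanishing of a regulator, and nothing about the local components of $\Pi$ away from $\ell$.

\begin{introcorol}\label{C}
Let $A/\Q$ be an elliptic curve without complex multiplication, $E$ an imaginary quadratic field, and $\eta$ a ring class character of $E$ with $\eta^2\neq1$. For every $r\geq1$, the Shafarevich-Tate group of $\mathrm{Sym}^{2r}h^1(A)(r)\otimes\eta$ over $E$ is finite, and its Selmer groups with divisible coefficients vanish for almost all $\lambda$.
\end{introcorol}

The vanishing theorem of Newton and Thorne for adjoint Selmer groups \cite{NT1} does not cover Theorem \ref{B}. Indeed $V_\lambda$ is a summand of the adjoint of $V_\lambda\oplus\mathbf 1$, but this sum is reducible and has a repeated Hodge-Tate weight. We do not treat other weights, we do not make $N$ explicit, and we do not determine $H^1_f(E,V_\lambda)$ for the finitely many $\lambda$ such that $\Pi$ ramifies above $\ell$.

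\subsection*{Method and earlier work}

An alternating sum of Kudla-Rapoport cycles of codimension $r+1$ is a sum of supersingular components (Proposition \ref{primitive}; compare \cite[\S6]{LZ} for $r=1$). A linear form on the Chow group therefore yields a cusp form on $\mathrm U(m,m)$, fixed by one hyperspecial subgroup at $\p$, whose average over a second one is a theta series. The average of this theta series over the first subgroup is zero. Positivity of the Petersson product forces it to vanish, so the supersingular cycles are torsion. To bound their orders, we show that the special cycles involved generate a finitely generated module. This uses the congruence subgroup property for spin groups and a Sturm bound which is uniform in the characteristic.

Modularity of special cycles on integral models is due to Howard and Madapusi \cite{HM} for orthogonal groups over $\Q$. Convergence of formal Fourier-Jacobi series is due to Bruinier and Raum \cite{BR}, and to Raum \cite{Rau} and Pollack \cite{Po} in the unitary case. The induction of Section \ref{secFG}, which plays a Sturm bound against reduction theory, is Pollack's method; we also run it with integral coefficients. For the use of relations between special divisors to build higher Chow cycles, see Ma \cite{Ma} and the references there. The duality argument of Section \ref{secSelmer} follows Flach.

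\section*{Notations}

We put $d=[F:\Q]$, $F_S=\prod_{p\in S}F\otimes\Q_p$ and $\V_S=\V\otimes_FF_S$. An $S$-number is a positive integer whose prime factors lie in $S$. We write $T>0$ for a totally positive definite hermitian matrix over $E$, and $\|T\|=\mathrm N_{F/\Q}\det T$. At the place of $F$ under discussion, $\varpi$ is a uniformizer and $q$ is the size of the residue field.

Let $H=\mathrm U(m,m)$, with Siegel parabolic $P=\{\mathbf n(b)\mathbf m(c)\}$. Let $\mathfrak H\subset P$ be the unipotent radical of the standard parabolic with Levi factor $\GL_{r,E}\times\mathrm U(1,1)$. We regard $\SL_{2}$ as a subgroup of this $\mathrm U(1,1)$. Let $\psi$ be the standard additive character. Fix a unitary Hecke character $\chi$ of $E$, unramified outside $S$, extending the quadratic character of $E/F$. The Weil representation on functions of $m$ vectors satisfies
\[
\omega(\mathbf n(b)\mathbf m(c))\Phi(x)=\psi(\tr b(x,x))\,\chi(\det c)|\det c|_E^{n/2}\,\Phi(xc).
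\]
The group $G$ acts linearly, and $\SL_2$ acts on the last vector. We give $H$ and $\SL_2$ the $\cO_{F,S}$-structure conjugate to the standard one by $\mathrm{diag}(a^{-1},1)$. Thus $H(\cO_v)$ fixes the characteristic function of $\Lambda_v^m$ outside $S$.

For an $S$-number $N$, let $\Gamma(N)\subset\SL_2(\cO_{F,S})$ consist of the elements which are integral and congruent to $1$ modulo $N$ above $S$. Let $M(N)$ be the space of Hilbert modular forms of parallel weight $n$ for $\Gamma(N)$. We write $\gamma f=f|\gamma^{-1}$, and $\mathbf a(f,t)$ for Fourier coefficients.

\section{The Shimura variety and its special cycles}

\subsection{The integral models}

We use the moduli interpretation of \cite[\S\S3--5]{RSZ}. There are a finite extension $\widetilde E/E$, unramified outside $S$, and a CM abelian scheme $A_0$ over $B=\operatorname{Spec}\cO_{\widetilde E}[1/S]$, such that $\cX_B$ classifies polarized abelian schemes $A$ with $\cO_E$-action and level structure. At a geometric point $z$, the lattice
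\[
\LL_z=\mathrm{Hom}_{\cO_E}(A_0,A_z)[1/S]
\]
is positive definite hermitian. The level structure gives a $K_S$-orbit of isometric embeddings $\iota:\LL_z\otimes F_S\to\V_S$. The pair $(\LL_z,\iota)$ depends only on the image of $z$ in $\cX$.

Let $v$ be a place of $\widetilde E$ above a split prime of $S$, and let $u$ be the place of $F$ below it. Enlarge $\widetilde E$ once and for all, and choose the CM type of $A_0$ according to $v$. Drinfeld level structures then give a regular projective flat model $\cX_v$ over $\cO_{\widetilde E,v}$, at every level which is principal at $u$. It is smooth if the level at $u$ is maximal. The transition maps are finite flat, and they are \'etale if the level at $u$ does not change. See \cite[III.4]{HT}, \cite[\S4]{RSZ} and \cite[\S7]{LL}.

\begin{defi}
A \emph{chain} is a finite sum $\sum(Z_i,g_i)$, where $Z_i\subset X_{\widetilde E}$ is integral of codimension $r$ and $g_i$ is a non-zero rational function on $Z_i$. Its divisor on a model is $\sum\dv g_i$, computed on the closures of the $Z_i$. It is \emph{admissible} if its divisor has no vertical component on any of the models $\cX_v$ with $v\nmid w$. Let $\Ch$ be the group of cycles of codimension $m$ on $\cX_B$, modulo divisors of admissible chains.
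\end{defi}

\subsection{The supersingular locus}\label{ss}

Let $\p$ be an inert prime. Let $\V^\p$ be the totally positive definite space which agrees with $\V$ at the finite places other than $\p$, and put $G^\p=\mathrm U(\V^\p)$. By uniformization and \cite{VW}, the supersingular locus has pure dimension $r$. Its set of components $\cY_\p$ is the set of isomorphism classes of pairs $(\LL,\iota)$, where $\LL\subset\V^\p$ is an $\cO_{E,S}$-lattice with $\LL=a\p\LL^\vee$, and $\iota$ is a $K_S$-orbit of isometries $\LL\otimes F_S\simeq\V_S$. On the open BT stratum of this component we have $(\LL_z,\iota)\simeq(\LL,\iota)$. Frobenius preserves these labels, so every component is defined over $\mathbb F_{q^2}$.

Let $z$ be a point above $\p$ with values in $k=\overline{\mathbb F}_q$. Let $M_0\oplus M_1$ be the relative Dieudonn\'e module of $A_z[\p^\infty]$. Put $\tau=\varpi^{-1}\mathcal F^2$ and $Z=\mathcal VM_1$, which has colength one in $M_0$. Then $Z\cap\tau Z$ has colength at most one in $Z$, and
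\[
\mathrm{Hom}_{\cO_E}(A_0[\p^\infty],A_z[\p^\infty])=Z^{\tau=1}.
\]
On the open stratum labelled by $\LL$, the lattice $\varpi Z$ defines a subspace $U$ of $(\LL/\p\LL)\otimes k$. It has a basis $y,\tau y,\dots,\tau^{r-1}y$, where $y$ lies in no proper $\mathbb F_{q^2}$-rational subspace. This is the description of the stratum as a Coxeter variety \cite{Vo,VW}.

\subsection{The special cycles}

For $T>0$ of size $j$, let $\cZ(T)$ classify tuples $x$ of $j$ homomorphisms $A_0\to A$ with Gram matrix $T$. It is unramified over the model and locally cut out by $j$ equations \cite[Proposition 3.5]{KR}.

\begin{lem}\label{dimension}
Let $j\leq m$. On $\cX_B$, and on each smooth $\cX_v$, the scheme $\cZ(T)$ is a local complete intersection of codimension $j$. It has no vertical component, except possibly when $j=m$, in which case each vertical component dominates a supersingular component at a non-split place.
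\end{lem}

\begin{proof}
The generic fiber has codimension $j$, and every component has dimension at least $n-j\geq r$. Since the supersingular locus has dimension $r$, it suffices to prove the following: a component $Y$ of a special fiber of $\cZ(T)$, not supersingular if the place is non-split, has dimension at most $n-1-j$.

Let $u$ be the underlying place of $F$, and rescale the forms if $u\mid a$. Let $z$ be a general closed point of $Y$ and put $\mathbb H=\mathrm{Hom}_{\cO_E}(A_0[u^\infty],A_z[u^\infty])$. We claim that $\mathbb H$ is self-dual. If $u$ splits, this follows from the splitting of the connected-\'etale sequence. If $u$ is inert, the Hodge slopes of $(Z,\tau)$ are $(-1,0,\dots,0,1)$ and its Newton slopes are not all zero. The negative Newton slopes therefore add up to $-1$, so the break points lie on the Hodge polygon. By the Hodge-Newton decomposition \cite[Theorem 1.6.1]{Ka}, the supersingular part of $A_z[u^\infty]$ is an orthogonal direct factor. The other factor is not isoclinic, so it has mixed signature. Hence the supersingular part is a principally polarized power of $A_0[u^\infty]$, which proves the claim.

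Let $e$ be the rank of $\mathbb H$. The locus where all of $\mathbb H$ deforms is the deformation space of the complementary factor, so it is formally smooth of relative dimension $n-1-e$. The equations attached to a basis of $\mathbb H$ are thus part of a regular system of parameters of the special fiber. The saturation in $\mathbb H$ of the span of $x$ is an integral overlattice of that span. There are finitely many such overlattices, and integrality of a quasi-homomorphism is a closed condition. As $z$ is general, the saturation deforms along $Y$. So $Y$ lies in a smooth formal subscheme of dimension $n-1-j$.
\end{proof}

Let $\Phi$ be a $K_S$-invariant Schwartz function on $\V_S^j$, and $L\subset E^j$ an $\cO_{E,S}$-lattice. Let $\cZ(T,L,\Phi)$ be the cycle on $\cX_B$ of the tuples $x$ of quasi-homomorphisms with Gram matrix $T$ and $x(L)\subset\LL_z$, weighted by $\Phi(\iota x)$. We omit $L$ when $L=\cO_{E,S}^j$. By construction,
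\begin{equation}\label{linear}
\cZ(T,cL,\Phi)=\cZ(c^*Tc,L,\Phi(\,\cdot\,c^{-1}))\qquad\text{for } c\in\GL_j(E).
\end{equation}
For $j=m$ we also define the \emph{theta cycle}
\[
\vartheta_\p(T,L,\Phi)=\sum_{Y=(\LL,\iota)\in\cY_\p}\ \sum_{\substack{(x,x)=T\\ x(L)\subset\LL}}\Phi(\iota x)\,[Y].
\]
We use the same symbol for its pullback to $\cX_B$. If $L\subset L'\subset\p^{-1}L$ and $L'/L$ has dimension $i$ over $\mathbb F_{q^2}$, put $\mu(L'/L)=(-1)^iq^{i(i-1)}$. This is the M\"obius function: its sum over the subspaces of a non-zero space is $0$.

\begin{prop}\label{primitive}
Suppose that $T>0$ has size $m$ and that $\varpi^{-1}T$ is unimodular on $L_\p$. Then, as cycles on $\cX_B$,
\[
\sum_{L\subset L'\subset\p^{-1}L}\mu(L'/L)\,\cZ(T,L',\Phi)=\vartheta_\p(T,L,\Phi).
\]
\end{prop}

\begin{proof}
Consider first a point $(z,x)$ not above $\p$. The $\p$-divisible groups are rigid there, and their lattice of homomorphisms $\mathbb H$ is self-dual of rank $n$. Near $(z,x)$, the locus attached to $L'$ equals the one attached to $L$ if $x(L')\subset\mathbb H$, and is empty otherwise. The image of $L$ in $\mathbb H/\varpi\mathbb H$ is totally isotropic, so it has dimension at most $r$. The quotients $L'/L$ which occur are therefore the subspaces of a non-zero space, and their contributions cancel.

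By Lemma \ref{dimension}, only components $(\LL,\iota)\in\cY_\p$ remain. The form on $\LL$ is divisible by $\p$. Hence only $L'=L$ contributes, and $x(L)$ has an $m$-dimensional image $\overline L$ in $\LL/\p\LL$. We must show that each $x$ has multiplicity one.

Let $z$ lie in the open stratum, and let $(R,\mathfrak m)$ be the completed strict local ring of $\cX$ at $z$. By Grothendieck-Messing theory, the universal deformation over $R/\mathfrak m^2$ is given by a linear form $M_0\to R/\mathfrak m^2$ lifting $M_0\to M_0/Z$. In a suitable basis it has coordinates $(1,t_1,\dots,t_{n-1})$, where $\varpi,t_1,\dots,t_{n-1}$ generate $\mathfrak m$. A homomorphism lifts exactly when this form kills it. We get an isomorphism
\begin{equation}\label{GM}
Z/\varpi Z\xrightarrow{\ \sim\ }\mathfrak m/\mathfrak m^2
\end{equation}
sending each homomorphism to its equation. It remains to see that $\overline L_k\cap U=0$. The rational space $(\LL/\p\LL)/\overline L$ has dimension $r$, and over $k$ it is spanned by the $\tau$-iterates of $y$. So the first $r$ iterates are independent in it, as required.
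\end{proof}

\section{Relations between special cycles}

\subsection{The test functions}

Write $\V_w=W\oplus W^*$, so that $G(F_w)=\GL(W)$. Let $T_i$ be the Hecke operator at $w$ of the cocharacter $(1^i,0^{n-i})$, and put
\[
\mathbf t=\sum_{i=0}^n(-1)^iq^{i(i-1)/2-ir}\,T_i.
\]
It acts by $\prod(1-\alpha_i)$ on an unramified representation with Satake parameters $\alpha_i$.

\begin{lem}\label{hecke}
Let $x'\in\V_w^r$ have invertible Gram matrix, and let $G_{x'}\simeq\GL_{m}(F_w)$ be its stabilizer.
\begin{enumerate}
\item A $G_{x'}$-invariant linear form on a smooth representation of $G(F_w)$ kills $\mathbf t\xi$ for every $K_w$-fixed vector $\xi$.
\item We have $\det(G_{x'}\cap K_w)=\cO_w^\times$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), we show that $\mathbf t$ kills all functions on $G_{x'}\backslash G(F_w)/K_w$. It suffices to treat those of finite support. They are restrictions of $K_w$-invariant Schwartz functions on $\V_w^r$. A partial Fourier transform turns these into functions $\phi$ on $W^{2r}$, with the linear action twisted by $|\det|^{-r}$. Then
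\[
\mathbf t\phi(y)=\sum_g(-1)^iq^{i(i-1)/2}\phi(g^{-1}y),
\]
where $g\cO_w^n$ runs over the lattices between $\varpi\cO_w^n$ and $\cO_w^n$, and $i$ is the colength. The $2r$ vectors $y$ lie in a hyperplane, and $\phi(g^{-1}y)$ depends only on the intersection of $g\cO_w^n$ with it. An intersection of colength $i$ comes from $q^i$ lattices of colength $i$ and from one of colength $i+1$. These terms cancel.

For (2), the orthogonal complement of $x'$ consists of subspaces of $W$ and $W^*$ of dimension $m>n/2$. They contain integral vectors $y$ and $y^*$ with $\langle y,y^*\rangle=1$. The elements $1+(s-1)y\otimes y^*$, for $s\in\cO_w^\times$, have determinant $s$.
\end{proof}

Let $\cS$ be the image under $\mathbf t$ of the $K_S$-invariant Schwartz functions on $\V_S^m$. It is stable under $H(F_S)$ and spanned by $\Z$-valued functions. By Lemma \ref{hecke}, every $\Phi\in\cS$ satisfies
\begin{equation}\label{support}
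\Phi(x)=0\quad\text{if $x_w$ lies in a non-degenerate free submodule of rank $r$.}
\end{equation}

\subsection{The relations coming from divisors}

For $T'>0$ of size $r$, $t\in F$ and $\Phi\in\cS$, let $\mathbf c(T',t,\Phi)$ be the sum of the $\cZ(T,\Phi)$ over all $T>0$ with diagonal blocks $T'$ and $t$.

\begin{prop}\label{divisors}
\begin{enumerate}
\item For every homomorphism $\nu:\Ch\to\CC$, the numbers $\nu(\mathbf c(T',t,\Phi))$ are the Fourier coefficients of a Hilbert modular form of weight $n$. It depends $\SL_2(\cO_{F,S})$-equivariantly on $\Phi\in\cS$.
\item Let $K'$ be an open subgroup of $\prod_{v\mid S,\,v\neq w}K_v$. There is an integer $N_0$, depending only on $K'$, with the following property. Let $R\subset\CC$ be a ring containing $1/N_0$. Suppose that $\sum_jc_j\mathbf a(\gamma_jf,t_j)=0$ for all $f\in M(N)$, where $c_j\in R$ and $\gamma_j\in\SL_2(\cO_{F,S})$. Let $\Phi\in\cS$ be fixed by $\Gamma(N)$, and suppose that the $\Phi_j=\omega(\gamma_j)\Phi$ are $R$-valued and $K'$-invariant in the last vector. Then
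\[
\sum_jc_j\,\mathbf c(T',t_j,\Phi_j)=0\quad\text{in }\Ch\otimes R.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We may take $K'$ to be a product of local subgroups, principal above the split primes. Let $\Phi_j\in\cS$ be any finite family of $R$-valued functions which are $K'$-invariant in the last vector. Fix $x'\in\V_S^r$ with Gram matrix $T'$, and put $\phi_j=\Phi_j(x',\cdot)$. Let $X'$ be the Shimura variety over $\widetilde E$ whose level is $K'$ above $S$ away from $w$, and the common stabilizer of the $\phi_j$ in $K_w$ at $w$. Let $D$ be the generic fiber of the divisor $\sum c_j\cZ(t_j,\phi_j)$ at this level.

\textbf{Step 1: the generic fiber.} View $\V$ as a quadratic space of dimension $2n$ over $F$. Each component of $X'(\CC)$ has a finite cover which maps to a compact orthogonal Shimura manifold $Y_0$, attached to a neat congruence subgroup $\Delta$ of the spin group. We choose $\Delta$ hyperspecial outside $S$ and fixing the test functions. The divisor $D$ pulls back from the corresponding combination $D_0$ of special divisors on $Y_0$.

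The spin group has real rank two, so $\Delta^{\mathrm{ab}}$ is finite. Hence $\mathrm{Pic}(Y_0)$ embeds in $H^2(Y_0,\Z)$, whose torsion is dual to $\Delta^{\mathrm{ab}}$. The congruence kernel of this spin group is finite, by theorems of Kneser, Rapinchuk and Tomanov for quadratic forms in at least five variables, see \cite{PR}. Its hyperspecial subgroups outside $S$ are perfect. So the primes dividing $\#\Delta^{\mathrm{ab}}$ divide the order of the congruence kernel or the pro-order of a compact subgroup of $\mathrm{Spin}(F_S)$. They lie in a finite set independent of the level. The same is true for the degrees of our covers. We put all these primes into $N_0$.

Assume from now on that
\begin{equation}\label{assume}
[D_0]=0\text{ in }H^2(Y_0,\CC),\text{ for every component and every }x'.
\end{equation}
Then $D$ vanishes in $\mathrm{Pic}(X'_\CC)\otimes R$, hence in $\mathrm{Pic}(X')\otimes R$. We write $D=\dv g$, with $g$ an $R$-combination of rational functions.

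\textbf{Step 2: vertical divisors.} Let $v\nmid w$ be a place outside $S$, or above a split prime of $S$. On the model of $X'$ at $v$, write $\dv g=\overline D+D_v$ with $D_v$ vertical. We claim that $D_v$ is a multiple of the special fiber on each connected component. This is clear if the model is smooth.

In general, let the level at $w$ shrink. The group $\SL_n(F_w)$ acts trivially on connected components, hence on the irreducible components of the special fibers of the smooth models. Above each of them lie boundedly many components at Drinfeld level, and $\SL_n(F_w)$ has no proper subgroup of finite index. So it fixes these as well. Let $Y$ be a component of the special fiber and $\mathcal L$ the Hodge bundle, whose numerical class is ample and $G(F_w)$-invariant. The linear form
\[
\phi\longmapsto\overline{\cZ(t,\phi)}\cdot Y\cdot\mathcal L^{2r-1},
\]
normalized by degrees in the tower, is then $\SL_n(F_w)$-invariant. At $w$ it only involves the vectors of norm $t$, which form a single $\SL_n(F_w)$-orbit. So it is given by integration over that orbit, and it is $G(F_w)$-invariant. By Lemma \ref{hecke}(1) it kills each $\phi_j$. Thus $D_v\cdot Y\cdot\mathcal L^{2r-1}=0$ for all $Y$, and the claim follows from Zariski's lemma.

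By Lemma \ref{hecke}(2), the algebra of constants $H^0(X',\cO)$ depends only on $K'$. So do the multiplicities of the components of the special fibers, since the level at $w$ is \'etale. We put these multiplicities and the class numbers of the fields of constants into $N_0$. After multiplying $g$ by a constant, all $D_v$ are zero.

\textbf{Step 3: restriction.} Write $\Phi_j=\sum_i\mathbf 1_{C_i}\otimes\phi_{ij}$, where the $C_i\subset\V_S^r$ are disjoint compact open sets, each a product over the places. Only those $C_i$ which contain some $x'$ with Gram matrix $T'$ matter, and Steps 1 and 2 give a function $g_i$ for each of them. Pass to a level which preserves the $C_i$. By \eqref{support} and positivity, a point of $\cZ(T',\mathbf 1_{C_i})\cap\cZ(t_j,\phi_{ij})$ carries $m$ homomorphisms with Gram matrix $T>0$. By Lemma \ref{dimension}, the intersection is proper and is computed by lengths. Hence
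\[
\sum_i\dv\big(g_i|\cZ(T',\mathbf 1_{C_i})\big)=\sum_jc_j\,\mathbf c(T',t_j,\Phi_j).
\]
The same reasoning applies on $\cX_v$ for $v\nmid w$, because \eqref{support} only involves the level structure at $w$. There the intersections are finite over images of schemes $\cZ(T)$ in the smooth model, so their special fibers have dimension less than $r$. The chain on the left is therefore admissible. We push it forward to level $K$ and divide by the degree, whose prime factors divide the pro-order of $K_S$. We put these into $N_0$ too. We have shown that \eqref{assume} implies $\sum c_j\mathbf c(T',t_j,\Phi_j)=0$ in $\Ch\otimes R$.

Finally, by Kudla and Millson \cite{KM}, the generating series of the special divisors on $Y_0$ is a Hilbert modular form of weight $n$ with values in $H^2(Y_0,\CC)$, equivariantly in the test function. Its constant term vanishes here, by \eqref{support}. This gives \eqref{assume} in the situation of (2). For (1), take $R=\CC$: we have shown that $\nu(\mathbf c(T',t,\Phi))$ is a linear function of these cohomology classes.
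\end{proof}

\section{Finite generation and modularity}\label{secFG}

\subsection{Two Sturm bounds}

Let $R_\infty\subset\CC$ be the ring generated by $\Z[1/S]$ and the roots of unity whose order is an $S$-number.

\begin{lem}\label{sturm}
Fix an $S$-number $N_1\geq3$ and put $\Gamma=\Gamma(N_1)$. There is a constant $C$ such that the following holds for every $S$-number $N$ divisible by $N_1$ and every $t$.
\begin{enumerate}
\item On $M(N)$, the linear form $\mathbf a(f,t)$ is an $R_\infty$-combination of the forms $\mathbf a(\gamma f,s)$ with $\gamma\in\Gamma$ and $\tr s\leq C$.
\item For $f\in M(N)$ and $t$ totally positive,
\[
|\mathbf a(f,t)|\leq(N+\tr t)^C\max\{|\mathbf a(\gamma f,s)|:\gamma\in\Gamma,\ \tr s\leq C\log N\}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) We use the $q$-expansion principle and a smooth projective toroidal compactification of level $\Gamma$ over $\Z[1/S,\mu_{N_1}]$, see \cite{Rap,Lan}. Let $R=\Z[1/S,\mu_N]$. The forms with coefficients in $R$ make up a $\Gamma$-stable projective $R$-module $\mathcal M$ which spans $M(N)$. Suppose that $f\in\mathcal M$ is non-zero modulo a maximal ideal $\mathfrak l$, but that all $\mathbf a(\gamma f,s)$ with $\tr s\leq C$ lie in $\mathfrak l$. The product of the $e=[\Gamma:\Gamma(N)]$ translates of $f$ is a non-zero form modulo $\mathfrak l$, of level $\Gamma$ and weight $ne$. Its exponents have trace greater than $Ce$. So it vanishes to order at least $\epsilon Ce$ along a fixed boundary divisor $D$, for a fixed $\epsilon>0$. If $\mathcal L$ is the Hodge bundle and $\mathcal A$ is ample, we get
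\[
n\,\mathcal L\cdot\mathcal A^{d-1}\geq\epsilon C\,D\cdot\mathcal A^{d-1}.
\]
These numbers do not depend on $\mathfrak l$ or $N$, so this is false for large $C$. The map $f\mapsto(\mathbf a(\gamma f,s))_{\gamma,\,\tr s\leq C}$ is then injective modulo every $\mathfrak l$. Hence it is split injective, and $\mathbf a(\cdot,t)$ factors through it.

(2) A fundamental domain for $\Gamma$ is covered by finitely many translates $\delta_i\mathfrak S$, where $\delta_i\in\SL_2(F)$ and $\mathfrak S$ is a Siegel set on which all imaginary parts are at least $y_0$. Let $\Omega$ be the union of the sets $\delta_i\{x+\sqrt{-1}\,y_0\}$, where $x$ runs over a compact set of representatives modulo the translations in $\delta_i^{-1}\Gamma\delta_i$. Let $\mathsf M$ be the maximum of all $|\gamma f|$ on $\Omega$. By the maximum principle, $(\gamma f)|\delta_i$ is $O(\mathsf M)$ on $\mathfrak S$. Hence $\gamma f(x+\sqrt{-1}\,y)=O(\mathsf My^{-nd})$ for scalar $y\leq1$, and
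\[
\mathbf a(\gamma f,t)=O\big(\mathsf M(1+\tr t)^{nd}\big),
\]
with constants independent of $N$. There are $O((Nx)^d)$ exponents of trace at most $x$, for $x\geq 1$. So on $\Omega$, the terms with $\tr s>C\log N$ contribute at most $\mathsf M/2$ to the Fourier series of $\gamma f$ when $C$ is large. This bounds $\mathsf M$ by twice the largest sum $\sum_{\tr s\leq C\log N}|\mathbf a(\gamma f,s)|$, and (2) follows.
\end{proof}

\subsection{Induction on the discriminant}

\begin{prop}\label{fg}
Let $\cW\subset\cS$ be a finite set of $\Z$-valued functions.
\begin{enumerate}
\item For some $N\geq1$, the cycles $\cZ(T,\Phi)$ with $T>0$ and $\Phi\in\cW$ span a finitely generated submodule of $\Ch\otimes\Z[1/N]$.
\item For every $\nu:\Ch\to\CC$, the numbers $\nu(\cZ(T,\Phi))$ grow at most polynomially in $\|T\|$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\cW$ is stable under $\GL_m(\cO_E)$. The relevant $T$ lie in a fixed lattice, so those with bounded $\|T\|$ form finitely many $\GL_m(\cO_E)$-orbits. Let $D=\|T\|$ be large. The letter $C$ denotes constants depending only on $\cW$.

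Choose successively minimal $E$-independent vectors in $\cO_E^m$ for the trace of $T$, with values $l_1\leq\dots\leq l_m$. By Minkowski's second theorem, $(l_1\cdots l_m)^d\leq CD$. By Hadamard's inequality they span a sublattice of bounded index, so their matrix lies in a finite set modulo $\GL_m(\cO_E)$. As $\cO_{E,S}$ is principal, each member of this set is an element $c\in\GL_m(\cO_{E,S})$ times an upper triangular matrix. Using \eqref{linear}, and replacing $\Phi$ by one of the finitely many $\Phi(\,\cdot\,c^{-1})$, we reach
\[
T=\begin{pmatrix}T'&b\\ b^*&t\end{pmatrix},\qquad\|T'\|\leq CD^{r/m},\qquad\text{all entries of size at most }D^C.
\]
Choose $\Gamma=\Gamma(N_1)$ fixing all these functions, and $K'$ fixing them in the last vector.

Let $p$ be the prime below $w$. Among the matrices with diagonal blocks $T'$ and $t$ in the fixed lattice, $T$ is determined by $b$ modulo $p^k$ at $w$, for some $p^k\leq D^C$. Let $\Phi_1$ be the product of $\Phi$ with the characteristic function of this congruence. Then
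\[
\cZ(T,\Phi)=\mathbf c(T',t,\Phi_1).
\]
The function $\Phi_1$ is an average, over a finite $p$-group, of roots of unity times functions $\omega(h)\Phi$. Here $h\in\mathfrak H(F_w)$ has denominators at most $D^C$. The same holds for $\omega(\gamma)\Phi_1$ when $\gamma\in\Gamma$, because $\SL_2$ normalizes $\mathfrak H$. Moreover $\Phi_1$ is fixed by $\Gamma(N)$ for some $N\leq D^C$.

The Levi component of $h$ in $P$ is unipotent. Approximate it by an element of $\GL_m(\cO_{E,S})$ which is unipotent and close to $1$ at the other places above $S$. By \eqref{linear}, $\mathbf c(T',s,\omega(h)\Phi)$ is a sum of at most $(D+\tr s)^C$ terms. Each is a root of unity times a cycle $\cZ(T_1,\Phi)$ with
\[
\|T_1\|\leq\|T'\|(\tr s)^d.
\]

Now apply Lemma \ref{sturm}(1) and Proposition \ref{divisors}(2), and undo the substitution by $c$. In $\Ch\otimes R_\infty[1/N_0]$, our cycle is a combination of cycles $\cZ(T_1,\Phi')$ with $\Phi'\in\cW$ and $\|T_1\|\leq CD^{r/m}$. Here $N_0$ does not depend on $T$. Induction and faithful flatness give (1).

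For (2), let $\beta(D)$ be the maximum of $|\nu(\cZ(T,\Phi))|$ over $\|T\|\leq D$ and $\Phi\in\cW$. Fix $r/m<\theta<1$. Lemma \ref{sturm}(2) and Proposition \ref{divisors}(1) give $\beta(D)\leq D^C\beta(D^\theta)$ for large $D$. Iterating, $\beta(D)=O(D^{C/(1-\theta)})$.
\end{proof}

\subsection{The generating series}

Let $\nu:\Ch\to\CC$ and $\Phi\in\cS$. For $h\in H(\A_F)$, write its finite component outside $S$ as $\mathbf n(b)\mathbf m(c)k$ with $k$ integral. Let $L_c$ be the lattice defined by $c$, and put
\[
\varphi(h)=\chi(\det c)|\det c|_E^{n/2}\sum_{T>0}\nu\big(\cZ(T,L_c,\omega(h_S)\Phi)\big)\,\psi(\tr Tb)\,W_T(h_\infty).
\]
Here $W_T(h_\infty)$ is the value of $\omega(h_\infty)$ applied to the Gaussian of a positive definite space of dimension $n$, at a tuple with Gram matrix $T$.

\begin{prop}\label{modular}
The function $\varphi$ is a holomorphic cusp form on $H$, fixed by $H(\cO_v)$ outside $S$.
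\end{prop}

\begin{proof}
The series converges absolutely by Proposition \ref{fg}(2), and it is left $P(F)$-invariant by \eqref{linear}. Since $\cO_{E,S}$ is principal, it suffices to prove that its restriction to $H(F_S\times F_\infty)$ is invariant under $H(\cO_{F,S})$.

This group is generated by $P(\cO_{F,S})$ and $\SL_2(\cO_{F,S})$. Indeed, let $(\alpha;\beta)$ be a unimodular isotropic vector. Using $\GL_m$, we may assume that only the last entry of $\beta$ is non-zero. Then $\alpha_m/\beta_m\in F$, so an element of $\SL_2(\cO_{F,S})$ makes $\beta=0$. Using $\GL_m$ again we reach the first basis vector, and we conclude by induction on $m$.

Let $f_\Phi$ be the holomorphic function with Fourier coefficients $\nu(\cZ(T,\Phi))$ on the product of hermitian half-spaces, and let $\gamma\in\SL_2(\cO_{F,S})$. By Proposition \ref{divisors}(1), $\gamma f_\Phi-f_{\omega(\gamma)\Phi}$ vanishes on the block diagonal matrices of type $(r,1)$, for every $\Phi\in\cS$. As $\gamma$ normalizes $\mathfrak H(\cO_{F,S})$, it also vanishes on their translates by this group. These translates are dense, so the difference is zero. Finally, $\varphi$ is cuspidal because only matrices $T>0$ occur, for every $h$.
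\end{proof}

\section{The supersingular cycles}

\subsection{Two hyperspecial subgroups}

Fix an inert prime $\p$. Let $\mathcal K_j\subset H(F_\p)$ be the conjugate of $H(\cO_\p)$ by $\mathrm{diag}(\varpi^{-j},1)$. Let $e_j$ be the average over $\mathcal K_j$. On cusp forms it is an orthogonal projector for the Petersson product. If $\xi$ is a holomorphic cusp form fixed by some $\mathcal K_j$, with Fourier coefficients $\xi_T$, put
\[
\xi(T,L,h)=\chi(\det c)^{-1}|\det c|_E^{-n/2}\,\xi_T(\mathbf m(c)h),\qquad L=c\,\cO_{E,\p}^m,\quad h\in H(\A_F^\p).
\]
This vanishes unless $T$ is divisible by $\varpi^j$ on $L$.

\begin{lem}\label{trace}
There is a constant $\kappa>0$ such that, if $\xi$ is fixed by $\mathcal K_j$ and $T$ is divisible by $\varpi^{j+1}$ on $L$, then
\[
(e_{j+1}\xi)(T,L,h)=\kappa\sum_{L\subset L'\subset\varpi^{-1}L}\mu(L'/L)\,\xi(T,L',h).
\]
\end{lem}

\begin{proof}
The quotient $\mathcal K_{j+1}/(\mathcal K_j\cap\mathcal K_{j+1})$ is the set of Lagrangians in a hermitian space of dimension $2m$ over $\mathbb F_{q^2}$. Its orbits under $P\cap\mathcal K_{j+1}$ are indexed by $0\leq i\leq m$. The $i$-th orbit has $q^{(m-i)^2}$ elements for each $i$-dimensional subspace of $\mathbb F_{q^2}^m$. It is represented by a Weyl element lying in $\mathbf m(\mathrm{diag}(\varpi^{-1}1_i,1_{m-i}))\mathcal K_j$. As $\chi(\varpi)=-1$ and $n=2m-1$, a lattice $L'$ with $\dim L'/L=i$ receives a weight proportional to
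\[
(-1)^iq^{(m-i)^2+in}=q^{m^2}\mu(L'/L).\qedhere
\]
\end{proof}

The next lemma is in the spirit of the induction of B\"ocherer and Das \cite{BD}.

\begin{lem}\label{unimodular}
Let $\xi$ be a holomorphic cusp form fixed by $\mathcal K_1$. If $\xi(T,L,h)=0$ whenever $\varpi^{-1}T$ is unimodular on $L$, then $\xi=0$.
\end{lem}

\begin{proof}
The values $\xi_T(h)$ with $h\in H(\A_F^\p)$ determine $\xi$. If they are not all zero, choose a non-zero one for which the rank $j$ of $\varpi^{-1}T$ modulo $\varpi$ is maximal. Then $j<m$. After a rational change of basis, the upper left $j\times j$ block $T_1$ of $T$ is $\varpi$ times a unimodular matrix.

Let $H'=\mathrm U(m-j,m-j)$, and let $\mathfrak H'$ be the unipotent radical of the standard parabolic with Levi factor $\GL_{j,E}\times H'$. Restrict the $T_1$-th Fourier-Jacobi coefficients of holomorphic cusp forms to $(\mathfrak H'\rtimes H')(F_\p)\times H(\A_F^\p)$. They form a smooth representation of $(\mathfrak H'\rtimes H')(F_\p)$. By the Stone-von Neumann theorem it is $\omega_1\otimes\sigma$, where $\omega_1$ is the Weil representation attached to $T_1$ and $\sigma$ is a representation of $H'(F_\p)$. The group $\mathcal K_1\cap\mathfrak H'$ fixes a single line $\CC\phi_0$ in $\omega_1$. So the image of $\xi$ is $\phi_0\otimes y$, with $y\neq0$ fixed by $\mathcal K_1\cap H'$.

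The coefficients indexed by the $T>0$ with block $T_1$ separate the points of $\omega_1\otimes\sigma$. Each is the product of an evaluation on $\omega_1$ and a linear form on $\sigma$. The latter transforms under the Siegel unipotent radical of $H'$ by the character of the Schur complement $T_2$ of $T_1$. By maximality of $j$, the coefficient of $\phi_0\otimes y$ vanishes unless $\varpi^2$ divides $T_2$. So $y$ is fixed by $\mathbf n(b)$ whenever $\varpi^2b$ is integral. Together with $\mathcal K_1\cap H'$, these elements generate a group containing each coordinate copy of $\SL_2(F_\p)$, hence the whole unipotent radical. As $T_2\neq0$, all coefficients of $\phi_0\otimes y$ vanish. This is a contradiction.
\end{proof}

\subsection{Vanishing of the theta cycles}

\begin{prop}\label{torsion}
For all $\Phi\in\cS$ and $T>0$, the cycle $\vartheta_\p(T,\Phi)$ vanishes in $\Ch\otimes\CC$.
\end{prop}

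\begin{proof}
Let $\nu:\Ch\to\CC$, and let $\varphi$ be the cusp form of Proposition \ref{modular}. It is fixed by $\mathcal K_0$. For $Y=(\LL,\iota)\in\cY_\p$, form the theta series on $H$ of the lattice $\LL$, with test function $\Phi\circ\iota$ above $S$. Let $\Theta$ be the sum of these series with weights $\nu([Y])$. Its expansion is that of $\varphi$, with $\vartheta_\p$ in place of $\cZ$. It is cuspidal by \eqref{support}. It is fixed by $\mathcal K_1$, because $\LL_\p=\varpi\LL_\p^\vee$.

By Proposition \ref{primitive} and Lemma \ref{trace}, the form $e_1\varphi-\kappa\Theta$ satisfies the hypothesis of Lemma \ref{unimodular}. Thus $e_1\varphi=\kappa\Theta$.

By Lemma \ref{trace} again, the coefficients of $e_2\Theta$ count maps $x:L\to\LL$ which are injective modulo $\p$ and whose Gram matrix is divisible by $\varpi^2$. The image would be a totally isotropic subspace of dimension $r+1$ in $\LL/\p\LL$, for the non-degenerate form $\varpi^{-1}(\cdot,\cdot)$. There is none, so $e_2\Theta=0$. The groups $\mathcal K_0$ and $\mathcal K_2$ are conjugate by the long Weyl element of $\mathcal K_1$, so $e_0\Theta=0$ as well. Therefore
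\[
\kappa\langle\Theta,\Theta\rangle=\langle e_1\varphi,\Theta\rangle=\langle\varphi,\Theta\rangle=\langle\varphi,e_0\Theta\rangle=0.
\]
Hence $\Theta=0$, and $\nu$ kills every $\vartheta_\p(T,\Phi)$.
\end{proof}

Let $\Z[\cY_\p]^\vartheta$ be the group of integral cycles lying in the span of the $\vartheta_\p(T,\Phi)$, for $T>0$ and $\Phi\in\cS$. This span is defined over $\Q$.

\begin{theo}\label{uniform}
There is an integer $N\geq1$ such that $\Z[\cY_\p]^\vartheta$ maps to zero in $\Ch\otimes\Z[1/N]$ for every inert prime $\p$.
\end{theo}

\begin{proof}
Choose a modulus supported on $S$ such that units congruent to $1$ are squares in $F_S$. It suffices to treat the inert primes in one narrow ray class. Fix one of them, $\p_0$. Any other is $\p=b\p_0$, where $b$ is totally positive and $b=s^2$ for a unit $s$ of $F_S$. Dividing the form by $b$ and $\iota$ by $s$ gives a bijection
\begin{equation}\label{bijection}
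\cY_\p\simeq\cY_{\p_0},
\end{equation}
which commutes with the Hecke operators outside $S$. It takes $\vartheta_\p(bT,\Phi(s^{-1}\cdot))$ to $\vartheta_{\p_0}(T,\Phi)$.

Choose finitely many pairs $(T_i,\Phi_i)$, with $\Phi_i$ integral, whose theta cycles generate a subgroup of finite index $I$ in $\Z[\cY_{\p_0}]^\vartheta$. As $s$ stays in a compact group, the functions $\Phi_i(s^{-1}\cdot)$ form a finite set. For all but finitely many $\p$, each $T_i$ is unimodular at $\p$. Proposition \ref{primitive} then writes $\vartheta_\p(bT_i,\Phi_i(s^{-1}\cdot))$ as an integral combination of cycles $\cZ(bT_i,L',\Phi_i(s^{-1}\cdot))$.

We can write $L'=c\,\cO_{E,S}^m$ with $c\in\GL_m(E)$ in a fixed compact subset of $\GL_m(E\otimes_F F_S)$, because $\GL_m(\cO_{E,S})$ is cocompact in the latter group. By \eqref{linear}, all these cycles are of the form $\cZ(T,\Phi)$ with $\Phi$ in a finite set $\cW$ independent of $\p$.

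By Proposition \ref{fg}(1), our theta cycles lie in one finitely generated $\Z[1/N]$-module. By Proposition \ref{torsion} they lie in its torsion submodule, which is finite. We put its order and the index $I$ into $N$. For each of the finitely many remaining $\p$, the image of $\Z[\cY_\p]^\vartheta$ in $\Ch$ is finite by Proposition \ref{torsion}, and we put its order into $N$ too.
\end{proof}

\subsection{The generic part}

\begin{prop}\label{generic}
The span of $\Z[\cY_\p]^\vartheta$ contains the $\pi$-isotypic part of $\CC[\cY_\p]$ for every generic $\pi$.
\end{prop}

\begin{proof}
A generic $\pi$ has a non-zero global theta lift to $H$. If it lifts to a smaller group of the tower, this is Rallis' tower property. Otherwise we use \cite[Theorem 1.3]{GQT}: from dimension $n$ to dimension $n+1$, the lift is non-zero provided that all local lifts are non-zero and that the complete standard $L$-function is finite and non-zero at $1$. The local lifts are non-zero by (ii) above $S$, by \cite{Ho} at unramified places, and because of the Gaussian at infinity. The condition on the $L$-function follows from (i) and temperedness.

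Now let $f$ be a function on $\cY_\p$ which kills all theta cycles, and let $\mathbf t^\vee$ be the transpose of $\mathbf t$. The theta lift of $\mathbf t^\vee f$ vanishes for every test function which is $K_S$-invariant above $S$, Gaussian at infinity and standard elsewhere. Under $H$, the Gaussian and the standard functions generate the invariants of the corresponding compact subgroups of $G^\p$ \cite{Ho}. So the representation generated by $\mathbf t^\vee f$ has zero theta lift, and it has no generic constituent. By (iii), $f$ has no generic component either. Genericity is preserved by duality, and the result follows.
\end{proof}

Theorem \ref{A} follows by pushing forward from $\cX_B$ to $\cX$ and inverting $[\widetilde E:E]$.

\section{Selmer groups}\label{secSelmer}

We prove the two parts of Theorem \ref{B} together. For (2) we fix $\lambda$. For (1) we may assume that $\overline V_\lambda$ is large for some $\lambda$. In both cases, let $\ell_0$ be its residue characteristic.

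\subsection{Choice of the Shimura variety}

Let $S_0$ consist of $2$ and the primes at which $E$ or $\Pi$ ramifies. By Dirichlet's theorem, we can choose successively distinct primes $p_1,p_2,p_3\equiv3\bmod4$, outside $S_0\cup\{\ell_0\}$, such that
\begin{itemize}
\item the primes of $S_0$ split in $\Q(\sqrt{-p_1})$;
\item $p_1$ splits in $\Q(\sqrt{-p_2})$;
\item $p_2$ splits in $\Q(\sqrt{-p_3})$, and $p_3$ splits in $\Q(\sqrt{-p_1})$.
\end{itemize}
We replace $E$ by $E(\sqrt{-p_1},\sqrt{-p_2},\sqrt{-p_3})$ and $\Pi$ by its base change. Ramification at the $p_i$ shows that $\Pi$ stays cuspidal, and that largeness is preserved for $\ell\neq p_i$. Restriction preserves the Selmer conditions. It is injective for $V_\lambda$, and for $V_\lambda/V_\lambda^\circ$ if $\ell$ is odd. So we lose nothing. Now $F\neq\Q$, and $2$ and all primes at which $E$ or $\Pi$ ramifies are split.

By (c) and Chebotarev's theorem, there is a place $w\nmid\ell_0$, above a split prime, at which $\Pi$ is unramified and does not have the Satake parameter $1$. Let $S$ be a set of split primes containing all those just mentioned, and large enough for $\cO_{F,S}$ and $\cO_{E,S}$ to be principal. Choose $\V$ non-split at exactly one finite place, and let $a$ generate the corresponding prime of $\cO_{F,S}$. Choose $K$ such that $\Pi$ has fixed vectors above $S$. We take $K_v$ maximal wherever $\Pi$ is unramified, except at one place prime to $w\ell_0$ which ensures neatness.

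We use two known results. The first follows from the base change and multiplicity one theorems of Labesse \cite[Corollaire 5.3, Th\'eor\`emes 5.4 and 5.9]{La} and from Shin \cite[Theorem 6.4, Corollaries 1.3 and 6.8]{Sh}. Shin works with the similitude group, which is a quotient of $\mathrm{Res}_{\Q(\sqrt{-p_1})/\Q}\mathbb G_m\times\mathrm{Res}_{F/\Q}G$.

\begin{theo}\label{cohomology}
In the present situation, $\Pi$ and $\Pi^\vee$ descend to $G^\p$ and occur in $\CC[\cY_\p]$. Their descents have the same local components above $S$, and these are tempered. For the Hecke eigensystem of one of $\Pi$ and $\Pi^\vee$, the isotypic part of $H^{2r}(X_{\overline E},\overline\Q_\ell(r))$ is a direct sum of copies of $V_\lambda^\vee$ whenever $V_\lambda$ is absolutely irreducible.
\end{theo}

In particular these descents are generic. The second result is due to Xiao and Zhu \cite[\S\S1 and 7]{XZ}; see also \cite[Appendices A and B]{LTXZZ}.

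\begin{theo}\label{intersection}
Let $\p$ be an inert prime with $F_\p=\Q_p$. The intersection matrix of $\cY_\p$ in the special fiber is a spherical Hecke operator at $\p$. On a representation whose base change has Satake parameters $1,\alpha_1^{\pm1},\dots,\alpha_r^{\pm1}$, it acts by
\[
p^{r(r+1)}\prod_{i=1}^r(\alpha_i+\alpha_i^{-1}-2).
\]
\end{theo}

The leading constant, which matters below, can be checked directly. By \eqref{GM}, two closed BT strata meeting in a single point do so transversally. So the coweight $(1^r,0,(-1)^r)$ occurs with coefficient one.

\subsection{The cohomology classes}

Enlarge the coefficient field if necessary. By \eqref{bijection}, there are only finitely many Hecke modules $\Z[\cY_\p]$. So a single Hecke operator $e$, involving finitely many places, projects all of them and $H^{2r}(X)$ onto the eigensystem of Theorem \ref{cohomology}. Let $N$ be divisible by the integer of Theorem \ref{uniform}, by $[\widetilde E:E]$, by the primes in $S$, by the denominators of $e$, and by the order of the torsion in $H^*(X(\CC),\Z)$.

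In case (1), let $\lambda\nmid N$ be such that $\overline V_\lambda$ is large, and put $\mathsf V=\overline V_\lambda$ and $\mathsf T=(V_\lambda^\circ)^\vee$. In case (2), put $\mathsf V=V_\lambda$ and $\mathsf T=V_\lambda^\vee$.

\begin{prop}\label{classes}
Let $\p\nmid\ell$ be an inert prime of degree one, whose residue characteristic is not involved in $e$. Suppose that $1$ is a simple eigenvalue on $\mathsf V$ of the Frobenius of $E$ at $\p$. Then there is a class $\kappa_\p\in H^1(E,\mathsf T(1))$ such that
\begin{enumerate}
\item its image in $H^1(E_v,V_\lambda^\vee(1))$ lies in $H^1_f$ for all $v\neq\p$;
\item its residue at $\p$ gives a non-zero Frobenius-invariant linear form on $\mathsf V$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a non-zero $z$ in the image of $e$ on the supersingular cycles with $\lambda$-adic coefficients. In case (1), take it integral and primitive. The scalar in Theorem \ref{intersection} is non-zero, and it is a unit in case (1). So the class $\mathrm{cl}(z)$ is non-zero, even modulo $\lambda$ in case (1).

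The image of $e$ on $H^{2r}(X_{\overline E})(r)$ is a sum of copies of $\mathsf T$. This follows from Theorem \ref{cohomology} and, in case (1), from the absolute irreducibility of $\overline V_\lambda$. Hence there is an equivariant map $f:H^{2r}(X_{\overline E})(r)\to\mathsf T$ such that $f(\mathrm{cl}(z))$ is a non-zero form on $\mathsf V$.

By Theorem \ref{uniform} and Proposition \ref{generic}, $z$ is the divisor on $\cX_B$ of an admissible chain $u$ with $\lambda$-adic coefficients, which are integral in case (1). As $z$ is vertical, $u$ defines a class in $\mathrm{CH}^{r+1}(X_{\widetilde E},1)$ with these coefficients. Its \'etale regulator lies in $H^{2r+1}(X_{\widetilde E})(r+1)$ and is geometrically trivial for weight reasons. The Hochschild-Serre spectral sequence and $f$ give a class in $H^1(\widetilde E,\mathsf T(1))$. Let $\kappa_\p$ be its corestriction. The regulator commutes with localization sequences, so the residue of $\kappa_\p$ at $\p$ is $\pm[\widetilde E:E]f(\mathrm{cl}(z))$. This proves (2).

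Above $w$, the group $H^1(E_v,V_\lambda^\vee(1))$ is zero, since neither $V_\lambda$ nor $V_\lambda^\vee(1)$ has invariants there. Let $v\nmid\p w$ be a finite place of $\widetilde E$. All primes of $S$ are split, so $u$ has trivial divisor on a regular projective model at $v$. It therefore comes from $K_1$ of that model, after tensoring with $\Q$ \cite[Th\'eor\`eme 4]{So}.

If $v\nmid\ell$, the regulator then factors through $H^{2r+1}(Y,\Q_\ell(r+1))$, where $Y$ is the special fiber. This group vanishes, because the geometric cohomology of $Y$ in degree $i$ has weights at most $i$. If $v\mid\ell$, the model is smooth. By the comparison of the syntomic and \'etale regulators \cite{Ni}, \cite[\S9]{Be}, the class lies in the image of the Bloch-Kato exponential, hence in $H^1_f$. Corestriction preserves these conditions, and (1) follows.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{B}]
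Suppose that the Selmer group is non-zero. Then there is a non-zero class $c\in H^1(E,\mathsf V)$ which lies in it in case (2), or maps into it in case (1). Let $\mathcal N$ be the kernel of $\mathrm{Gal}_E$ on $\mathsf V$. It is normal in $\mathrm{Gal}_F$, by conjugate self-duality. By (b), $c$ is non-zero on $\mathcal N$.

Take $\gamma$ as in (d). The map $h\mapsto(c(h),c(\gamma h\gamma^{-1}))$ is an equivariant homomorphism from $\mathcal N$ to the sum of $\mathsf V$ and its conjugate $\mathsf V^\vee$. Both projections are non-zero, so its image spans the sum, by (a). Now
\[
c((h\gamma)^2)=c(h)+c(\gamma h\gamma^{-1})+c(\gamma^2).
\]
After replacing $\gamma$ by some $h\gamma$, we may therefore assume that $c(\gamma^2)\notin(\gamma^2-1)\mathsf V$. Together with (d), this is an open condition on $\gamma\in\mathrm{Gal}_F\setminus\mathrm{Gal}_E$. Here we use that $1$ is always an eigenvalue of $\gamma^2$, since it is a Satake parameter at every inert prime. By Chebotarev's theorem, we may take $\gamma$ to be a Frobenius element at a prime $\p$ as in Proposition \ref{classes}, at which $c$ is unramified.

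The local Tate pairings of $c$ with $\kappa_\p$ add up to zero. Those at $v\neq\p$ vanish, because the Bloch-Kato conditions are orthogonal \cite[Proposition 3.8]{BK}. Up to sign, the pairing at $\p$ is the value of the residue of $\kappa_\p$ on $c(\gamma^2)$. The kernel of this residue is exactly $(\gamma^2-1)\mathsf V$, so the value is non-zero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
By \cite{NT2} and quadratic base change, the motive is attached to a representation $\Pi$ as in Theorem \ref{B}. By Serre's open image theorem, the kernel of $\eta$ surjects onto $\mathrm{Aut}(A[\ell])$ for almost all $\ell$. For large $\ell$, the restriction of $\overline V_\lambda$ to this kernel is absolutely irreducible. As $\eta^2\neq1$, we get (a). The image contains a scalar $\eta(g)\neq1$, which gives (b) and (c). Finally $\eta(\gamma^2)=1$ for every $\gamma\in\mathrm{Gal}_\Q\setminus\mathrm{Gal}_E$. We can choose $\gamma$ acting on $A[\ell]$ as $\mathrm{diag}(s,1)$, where $s$ generates $\mathbb F_\ell^\times$, and this gives (d). So Theorem \ref{B}(1) applies.
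\end{proof}

\end{document}
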